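\documentclass[a4paper,11pt]{article}
\usepackage{a4wide}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tcolorbox}
\usepackage{hyperref}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue}

\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\BLP}{BLP}
\DeclareMathOperator{\AIP}{AIP}
\DeclareMathOperator{\BA}{BA}
\DeclareMathOperator{\SDP}{SDP}
\DeclareMathOperator{\SDA}{SDA}
\DeclareMathOperator{\CLAP}{CLAP}
\DeclareMathOperator{\Singl}{Singl}
\DeclareMathOperator{\PCSP}{PCSP}
\DeclareMathOperator{\CSP}{CSP}
\DeclareMathOperator{\supp}{supp}
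\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\first}{first}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtcolorbox{greybox}{boxrule=0pt,arc=0pt,colback=black!10,left=4pt,right=4pt}

\begin{document}

\title{Semidefinite versus Linear Programming for PCSPs\\ through Ramsey Lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that the basic semidefinite programming relaxation (SDP) and the singleton version of the basic linear programming relaxation solve exactly the same finite Promise Constraint Satisfaction Problems. Together with a theorem of Zhuk, this shows that SDP solves a template if and only if the template has palette symmetric polymorphisms of all sizes, which answers a question of Brakensiek, Guruswami, and Sandeep. The equivalence persists in the presence of integer equations: The ``SDP + affine IP'' relaxation has the same power as the CLAP algorithm, and its singleton version has the same power as singleton ``LP + affine IP''. Iterating the singleton construction on top of these LP and SDP relaxations gives nothing further.

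On individual instances, SDP and singleton LP are incomparable. We relate them by lifting an instance accepted by one of them to a larger instance that is accepted by the other and maps to the same small structures. The lift for SDP relies on the recently proved homogeneous dual Ramsey theorem.
\end{abstract}

\section{Introduction}
\label{sec_intro}

When is semidefinite programming really needed, and when can linear programming take its place? The \emph{constraint satisfaction problem} ($\CSP$) is a setting in which this question can be made precise. For a fixed finite relational structure $\A$, the problem $\CSP(\A)$ asks whether a given structure $\X$ admits a homomorphism to $\A$, written $\X\to\A$. If the aim is to satisfy as many constraints as possible, the basic semidefinite programming relaxation ($\SDP$) gives the best possible approximation under the Unique Games Conjecture~\cite{Rag08}. If the aim is to decide whether all constraints can be satisfied, it is dispensable. Indeed, $\SDP$ solves precisely the $\CSP$s of bounded width~\cite{BK16,TZ18}, and these are already solved by singleton arc consistency~\cite{Kozik21}. This equivalence comes from classifying the problems solved by each algorithm, by means of the structure theory of finite algebras.

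No such classification is available for \emph{promise} $\CSP$s~\cite{AGH17,BG21,BBKO21}. Here, one fixes two finite structures with $\A\to\B$, and $\PCSP(\A,\B)$ is the problem of distinguishing $\X\to\A$ from $\X\not\to\B$. Telling $3$-colourable graphs from graphs that are not even $100$-colourable is one example. Another is ``1-in-3 vs.\ not-all-equal'' satisfiability, which is tractable although both of the underlying $\CSP$s are NP-hard~\cite{BG21}.

The power of a relaxation for $\PCSP$s is usually described by identities satisfied by \emph{polymorphisms}, i.e., homomorphisms from powers of $\A$ to $\B$. The basic linear programming relaxation ($\BLP$) corresponds to symmetric polymorphisms, the affine integer programming relaxation ($\AIP$) to alternating ones~\cite{BBKO21}, and their combination $\BA$ to block-symmetric ones~\cite{BGWZ20}. Any relaxation $T$ has a \emph{singleton} version $\Singl(T)$, which repeatedly fixes one constraint to one tuple and discards the tuple if $T$ then rejects. Running $\AIP$ after $\Singl(\BLP)$ gives the $\CLAP$ algorithm of Ciardo and \v{Z}ivn\'y~\cite{CZclap}. Zhuk~\cite{Zhuk25} characterised these singleton algorithms by what he called \emph{palette} polymorphisms.

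The relaxation $\SDP$ has been missing from this picture. Brakensiek, Guruswami, and Sandeep asked which $\PCSP$s it solves, and which polymorphisms are responsible~\cite[Question~1.2]{BGS23}. They, and independently Ciardo and \v{Z}ivn\'y~\cite{CZminions}, proved that $\SDP$ solves a template exactly when a certain minion of tuples of orthogonal vectors maps to its polymorphisms. This criterion asks for a consistent rounding of all vector configurations. It does not exhibit a family of symmetric operations, and it does not locate $\SDP$ among the algorithms above. The same goes for the relaxation $\SDA$, which combines $\SDP$ with $\AIP$~\cite{CZsda}. In particular, the following has remained open:

\medskip
\noindent\emph{Does $\SDP$ solve any $\PCSP$ that is beyond the reach of the standard algorithms based on linear programming?}

\paragraph{Contributions}
We show that it does not, and we identify the exact linear counterpart of $\SDP$, with or without integer equations. Below, $\Singl^k$ denotes the $k$-fold iterate of $\Singl$.

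\begin{greybox}
\begin{thm}
\label{thm_main}
Let $(\A,\B)$ be a finite $\PCSP$ template. In each of the following three groups, either every test solves $\PCSP(\A,\B)$ or none does:
\begin{enumerate}
\item[$(a)$] $\SDP$, and the tests $\Singl^k(\BLP)$ and $\Singl^k(\SDP)$ for all $k\geq 1$;
\item[$(b)$] $\SDA$ and $\CLAP$;
\item[$(c)$] the tests $\Singl^k(\BA)$ and $\Singl^k(\SDA)$ for all $k\geq 1$.
\end{enumerate}
\end{thm}
\end{greybox}

Divide the $mn$ arguments of a function into $n$ blocks of size $m$. An input is a \emph{palette tuple} if every value occurring in it fills some block entirely. The function is \emph{$(m,n)$-palette symmetric} if, on palette tuples, it is invariant under permuting the arguments within each block. Zhuk proved that $\Singl(\BLP)$ solves a finite $\PCSP$ if and only if there are $(m,n)$-palette symmetric polymorphisms for all $m,n$~\cite[Table~1]{Zhuk25}. We thus obtain the following answer to the question from~\cite{BGS23}.

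\begin{greybox}
\begin{cor}
\label{cor_main}
Let $(\A,\B)$ be a finite $\PCSP$ template. Then $\SDP$ solves $\PCSP(\A,\B)$ if and only if $(\A,\B)$ has an $(m,n)$-palette symmetric polymorphism for all $m,n\in\N$.
\end{cor}
\end{greybox}

In the same way, Zhuk's characterisations of $\CLAP$ and $\Singl(\BA)$ apply to all tests in groups $(b)$ and $(c)$, respectively. It also follows that each $\PCSP$ solved by $\SDP$ is solved by a constant level of the Sherali--Adams LP hierarchy (Corollary~\ref{cor_SA}). In the other direction, each $\PCSP$ solved by singleton arc consistency is solved by $\Singl(\BLP)$ and hence by $\SDP$.

Theorem~\ref{thm_main} cannot be proved by turning a solution to one relaxation into a solution to another on the same instance. Each of $\SDP$ and $\Singl(\BLP)$ accepts instances that the other rejects, and the theorem fails if $\B$ is allowed to be infinite (Appendix~\ref{app_incomparable}). We therefore change the instance. First, we isolate a linear-algebraic property, \emph{regularity}, shared by the instances accepted by either algorithm. Then we show that an instance $\X$ with this property has a \emph{lift} $\Y$ that is accepted by the algorithm of our choice and satisfies $\Y\to\B$ only if $\X\to\B$. The variables of $\Y$ are long words whose letters are local pieces of relaxed solutions to $\X$. A homomorphism to $\B$ is a finite colouring of these words. By Ramsey theory, on a suitable subfamily it depends only on how often each letter occurs and on the order in which the letters first appear. Our task is to design words for which these data agree between all constraints sharing a variable.

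Our results concern the decision problem and the basic $\SDP$ of~\cite{BGS23,CZminions}. We make no claim about the higher levels of the Sum-of-Squares hierarchy.

\paragraph{Related work}
The closest earlier work is that of Zhuk~\cite{Zhuk25}. The idea of using the finiteness of $\B$, through a Ramsey theorem for words, to show that different relaxations have equal power is his. He applied the Hales--Jewett theorem to the minions of skeletal matrices originating in~\cite{CZclap}, and deduced that fixing variables is as powerful as fixing constraints in most singleton algorithms. For $\SDP$, the lengths of vectors have to be preserved, so we need a Ramsey theorem that respects letter frequencies. This is the homogeneous dual Ramsey theorem, asked for in~\cite{KST17} and recently proved by Hubi\v{c}ka, Kone\v{c}n\'y, Soki\'c, and Todor\v{c}evi\'c~\cite{HKST26}, who also report an independent proof announced by Bourneuf, Kiladjian, and Thomass\'e. Representing points of a sphere by words with prescribed letter frequencies is a familiar device in Euclidean Ramsey theory~\cite{FR90}. Our lifts have the property known from the sparse incomparability lemma~\cite{FV98} and the partite construction~\cite{NR89}, with feasibility of a relaxation in place of large girth.

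\paragraph{Organisation}
Section~\ref{sec_prelims} states the two Ramsey theorems that we use and defines the relaxations. Sections~\ref{sec_regular} and~\ref{sec_lifts} introduce regularity and lifts. The two main constructions, a lift for $\SDP$ and a lift for singleton tests, are in Sections~\ref{sec_sdp_lift} and~\ref{sec_singleton_lift}. They are combined in Section~\ref{sec_proof} to prove Theorem~\ref{thm_main}. Appendix~\ref{app_notes} contains further comparisons between the relaxations.

\section{Preliminaries}
\label{sec_prelims}

\paragraph{Notation}
We write $\N=\{1,2,\dots\}$ and $[n]=\{1,\dots,n\}$. For a finite set $D$ and $a\in D$, the corresponding standard unit vector of $\R^D$ is $\be_a$. If $E\subseteq D$, we identify $\R^E$ with the set of vectors in $\R^D$ whose support lies in $E$. A map $\pi:D\to D'$ is identified with the linear map $\R^D\to\R^{D'}$ sending $\be_a$ to $\be_{\pi(a)}$. Thus, it acts on matrices with rows indexed by $D$, and
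\begin{align}
\label{eqn_diag}
\pi\diag(z)\pi^T=\diag(\pi z)\qquad\mbox{for each }z\in\R^D.
\end{align}
The symbol $\KK$ always stands for one of the rings $\R$ and $\Z$.

\subsection{Ramsey theorems for words}

A \emph{word} of length $m$ over an alphabet $\Gamma$ is a map $u:[m]\to\Gamma$. Its \emph{content} records the number of occurrences of each letter. We let $\first(u)$ be the list of the distinct letters of $u$ in order of first occurrence. For $p:[N]\to[m]$, the composition $u\circ p$ is a word of length $N$. We call $p$ \emph{balanced} if every element of $[m]$ has exactly $N/m$ preimages.

\begin{thm}[\cite{GR71}]
\label{thm_GR}
Let $\Gamma$ be finite and let $m,\ell\in\N$. There is $N\in\N$ such that, for every $\chi:\Gamma^N\to[\ell]$, some surjection $p:[N]\to[m]$ satisfies $\chi(u\circ p)=\chi(u'\circ p)$ for all $u,u'\in\Gamma^m$ with $\first(u)=\first(u')$.
\end{thm}

This is the dual Ramsey theorem of Graham and Rothschild. In its usual form, applied successively for $k=1,\dots,m$, it states that any colouring of the partitions of a large enough set $[N]$ with a given number of colours admits a partition into $m$ classes such that the colour of a coarsening depends only on its number $k$ of classes. To obtain the form above, number the classes of each partition by their least elements, and colour a partition $q:[N]\to[k]$ by the tuple $(\chi(s\circ q))_{s\in\Gamma^k}$.

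The second result is the partite lemma underlying the homogeneous dual Ramsey theorem. It is the case $k=d$ of~\cite[Lemma~12]{HKST26}.

\begin{thm}[\cite{HKST26}]
\label{thm_HKST}
Let $d,m,\ell\in\N$ with $d\leq m$. There is a multiple $N$ of $m$ such that, for every $\chi:[d]^N\to[\ell]$, some balanced map $p:[N]\to[m]$ satisfies $\chi(u\circ p)=\chi(u'\circ p)$ for all $u,u'\in[d]^m$ that have the same content and begin with $1,2,\dots,d$.
\end{thm}

\subsection{Promise CSPs}

Structures are finite and relational, and they share a finite signature. A \emph{template} is a pair $(\A,\B)$ with $\A\to\B$. From now on, $\A$ is fixed. An \emph{instance} is a structure $\X$. Its \emph{variables} are the elements of its domain $X$, and its \emph{constraints} are the pairs $c=(R,\mathbf{x})$ with $\mathbf{x}\in R^\X$. A variable occurring in no constraint is irrelevant both to homomorphisms and to the relaxations, so we assume that there are no such variables and that $X\neq\emptyset$.

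Variables and constraints are together called \emph{nodes}. We set $A_v=A$ for a variable $v$, and $A_c=R^\A$ for a constraint $c=(R,\mathbf{x})$. For each position $i$ of $\mathbf{x}$, there is an \emph{arc} $e:c\to x_i$ carrying the map $\pi_e:A_c\to A_{x_i}$ given by $\pi_e(\mathbf{a})=a_i$. A homomorphism $\varphi:\Y\to\X$ sends the nodes of $\Y$ to nodes of $\X$ in the obvious way.

\subsection{Relaxations}
\label{subsec_relaxations}

A \emph{restriction} of $\X$ is a family $S=(S_c)$ of sets $S_c\subseteq A_c$, one for each constraint. Restrictions are ordered by componentwise inclusion. We write $S[c\mapsto a]$ for the restriction obtained by replacing $S_c$ with $\{a\}$.

A family $\lambda=(\lambda_t)$ of vectors $\lambda_t\in\R^{A_t}$, one for each node, is \emph{consistent} if $\pi_e\lambda_c=\lambda_v$ for every arc $e:c\to v$. Its \emph{support} is the restriction $(\supp\lambda_c)_c$. We consider three kinds of relaxed solutions.
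\begin{itemize}
\item An \emph{LP solution} is a consistent family of probability vectors.
\item An \emph{affine solution} is a consistent family of integer vectors, each summing to $1$.
\item An \emph{SDP solution} is a family $(M_t)$ of real matrices with a common finite number of columns, where the rows of $M_t$ are indexed by $A_t$, such that each $M_tM_t^T$ is diagonal of trace $1$ and $\pi_eM_c=M_v$ for every arc $e:c\to v$. Its support consists of the indices of the nonzero rows of the matrices $M_c$.
\end{itemize}
The last definition is the matrix form of the basic SDP given in~\cite{CZminions}; the rows are the usual SDP vectors. By~\eqref{eqn_diag}, the diagonals of the matrices $M_tM_t^T$ form an LP solution with the same support.

A \emph{test} accepts or rejects pairs $(\X,S)$. The tests $\BLP$, $\AIP$, and $\SDP$ accept if there is an LP, affine, or SDP solution, respectively, whose support is contained in $S$. The test $\BA$ (resp., $\SDA$) accepts if there is an LP (resp., SDP) solution with support $S'\subseteq S$ such that $\AIP$ accepts $(\X,S')$.

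Given a test $T$, we say that a restriction $S'$ is \emph{$T$-stable} if all sets $S'_c$ are nonempty and $T$ accepts $(\X,S'[c\mapsto a])$ for each constraint $c$ and each $a\in S'_c$. The test $\Singl(T)$ accepts $(\X,S)$ if some $S'\subseteq S$ is $T$-stable. The test $\CLAP$ accepts $(\X,S)$ if there is a $\BLP$-stable $S'\subseteq S$ such that $\AIP$ accepts $(\X,S')$. The deletion procedure from the Introduction computes the largest stable restriction, if there is one. In~\cite{Zhuk25}, these two tests are denoted by $\mathrm{CSingl}\,T$ and $\mathrm{CSinglBLP}+\mathrm{AIP}$.

A test \emph{accepts $\X$} if it accepts $(\X,(A_c)_c)$. All of our tests accept $\X$ whenever $\X\to\A$. A test \emph{solves} $\PCSP(\A,\B)$ if every instance that it accepts is homomorphic to $\B$.

For a homomorphism $\varphi:\Y\to\X$, the \emph{pullback} of a restriction $S$ of $\X$ is the restriction $\varphi^*S=(S_{\varphi(c)})_c$ of $\Y$. Relaxed solutions and stable restrictions pull back in the same way. Hence, every test $T$ built as above is \emph{monotone}:
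\begin{align}
\label{eqn_monotone}
T\mbox{ accepts }(\X,S)\mbox{ and }\varphi^*S\subseteq S'
\quad\Longrightarrow\quad
T\mbox{ accepts }(\Y,S').
\end{align}
In particular, $T$ accepts whenever $\Singl(T)$ does.

\section{Regular restrictions}
\label{sec_regular}

In this section, we describe what $\SDP$ and $\Singl(\BLP)$ have in common. Since we shall later need to work with parts of an instance, we use a slightly more general setting.

A \emph{system} $\Sigma$ consists of a finite set of nodes, divided into variables and constraints, a nonempty finite set $D_t$ for each node $t$, and finitely many arcs $e:c\to v$ from constraints to variables, each carrying a \emph{surjective} map $\pi_e:D_c\to D_v$. Parallel arcs are allowed, and each variable must have an incoming arc. Consistent families and LP solutions are defined as before. We denote by $\Lambda_\KK(\Sigma)$ the $\KK$-module of consistent families with entries in $\KK$.

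\begin{defn}
\label{defn_regular}
A system $\Sigma$ is \emph{$\KK$-regular} if
\begin{enumerate}
\item[(R1)] it has an LP solution all of whose entries are positive, and
\item[(R2)] for each node $t$, the projection $\Lambda_\KK(\Sigma)\to\KK^{D_t}$, $\lambda\mapsto\lambda_t$, is surjective.
\end{enumerate}
A restriction $S$ of an instance is \emph{$\KK$-regular} if it is the support of an LP solution $\mu$ and the system $\Sigma_S$, formed by the nodes and arcs of the instance with the sets $D_t=\supp\mu_t$, is $\KK$-regular.
\end{defn}

The system $\Sigma_S$ does not depend on $\mu$, as $D_v=\pi_e(S_c)$ for each arc $e:c\to v$. To verify (R2), it is enough to show that each unit vector is attained at each constraint. Hence, $\Z$-regularity implies $\R$-regularity. Observe also that the pullback of a $\KK$-regular restriction is $\KK$-regular.

\begin{prop}
\label{prop_accept_regular}
Let $S$ be a restriction of an instance $\X$.
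\begin{enumerate}
\item[$(i)$] If $S$ is the support of an SDP solution, it is $\R$-regular.
\item[$(ii)$] If $S$ is $\BLP$-stable, it is $\R$-regular.
\item[$(iii)$] If $S$ is $\BA$-stable, it is $\Z$-regular.
\item[$(iv)$] If $S$ is $\Z$-regular, $\AIP$ accepts $(\X,S)$.
\end{enumerate}
\end{prop}
\begin{proof}
For $(i)$, let $(M_t)$ be the SDP solution and let $\mu$ be the associated LP solution. Given $a\in S_c$, set $z=M_c^T\be_a/\mu_c(a)$. The family $(M_tz)_t$ belongs to $\Lambda_\R(\Sigma_S)$, and $M_cz=\be_a$.

For $(ii)$, each constraint $c$ and each $a\in S_c$ come with an LP solution $\lambda$ supported within $S$ such that $\lambda_c=\be_a$. The average of these solutions has support $S$, and the solutions themselves witness (R2). The proof of $(iii)$ is the same, with (R2) witnessed by affine solutions.

For $(iv)$, note that the sum of the entries of $\lambda_t$, in a consistent family $\lambda$, is constant on each connected component of the system. By (R2), this sum can be made $1$ on each component separately.
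\end{proof}

We call a consistent family a \emph{direction} if each of its vectors sums to $0$.

\begin{lem}
\label{lem_directions}
Let $t$ be a node of a $\KK$-regular system, and let $z\in\R^{D_t}$ sum to $0$. Then $z=h_t$ for some direction $h$. If $z$ is rational, $h$ can be chosen rational.
\end{lem}
\begin{proof}
By (R2), $z=\lambda_t$ for some real consistent family $\lambda$. Replace $\lambda$ by zero outside the connected component of $t$. For the last claim, observe that the conditions on $h$ form a linear system with rational coefficients.
\end{proof}

\section{Lifts}
\label{sec_lifts}

We now define the operation that lets us pass from one relaxation to another.

\begin{greybox}
\begin{defn}
\label{defn_lift}
Let $r\in\N$. A homomorphism $\varphi:\Y\to\X$ between instances is an \emph{$r$-lift} of $\X$ if, for each structure $\B$ with at most $r$ elements, $\Y\to\B$ implies $\X\to\B$.
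\end{defn}
\end{greybox}

Clearly, a composition of $r$-lifts is an $r$-lift. Both of our constructions have the following form. Suppose that each arc $e$ of $\X$ is given a word $u_e\in\Gamma^m$, where $\Gamma$ is finite, and let $\cP$ be a nonempty set of maps $[N]\to[m]$. We define an instance $\Y_\cP$ whose variables are the pairs $(v,u_e\circ p)$, where $e$ is an arc into $v$ and $p\in\cP$. For each constraint $c=(R,(x_1,\dots,x_n))$ of $\X$, with arcs $e_1,\dots,e_n$, and for each $p\in\cP$, it has the constraint
\[
c^p=\big(R,\,((x_1,u_{e_1}\circ p),\dots,(x_n,u_{e_n}\circ p))\big).
\]
The first projection is a homomorphism $\varphi:\Y_\cP\to\X$, and $\varphi(c^p)=c$. Different maps $p$ may give the same constraint; we fix one of them once and for all.

\begin{lem}
\label{lem_word_lift}
Let $r\in\N$, and let the words $u_e$ be as above.
\begin{enumerate}
\item[$(i)$] Suppose that, for each variable $v$, the list $\first(u_e)$ is the same for all arcs $e$ into $v$. Then, for some $N$, the set $\cP$ of all surjections $[N]\to[m]$ gives an $r$-lift $\Y_\cP\to\X$.
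\item[$(ii)$] Suppose that there is $d\in[m]$ such that, for each variable $v$, the words on the arcs into $v$ have the same content and the same prefix of length $d$, and all of their letters occur in this prefix. Then, for some multiple $N$ of $m$, the set $\cP$ of all balanced maps $[N]\to[m]$ gives an $r$-lift $\Y_\cP\to\X$.
\end{enumerate}
\end{lem}
\begin{proof}
Take $N$ from Theorem~\ref{thm_GR} in case $(i)$ and from Theorem~\ref{thm_HKST} in case $(ii)$, with $\ell=r^{|X|}$. Let $f:\Y_\cP\to\B$ be a homomorphism with $|B|\leq r$, and extend it arbitrarily to a map $X\times\Gamma^N\to B$. We claim that there is $p\in\cP$ such that, for each variable $v$, the value $f(v,u_e\circ p)$ is the same for all arcs $e$ into $v$. Sending $v$ to this value then yields a homomorphism $\X\to\B$, since it maps the tuple of each constraint $c$ to the image under $f$ of the tuple of $c^p$.

In case $(i)$, the claim follows by applying Theorem~\ref{thm_GR} to the colouring $y\mapsto(f(v,y))_{v\in X}$.

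In case $(ii)$, let $s_v:[d]\to\Gamma$ be the common prefix at $v$. For an arc $e$ into $v$, define $\tilde u_e\in[d]^m$ by $\tilde u_e(j)=j$ for $j\leq d$, and $\tilde u_e(j)=\min s_v^{-1}(u_e(j))$ for $j>d$. Then $u_e=s_v\circ\tilde u_e$. Moreover, the words $\tilde u_e$ on the arcs into $v$ have the same content and begin with $1,\dots,d$. The claim follows by applying Theorem~\ref{thm_HKST} to the colouring $y\mapsto(f(v,s_v\circ y))_{v\in X}$ of $[d]^N$.
\end{proof}

\section{A lift for SDP}
\label{sec_sdp_lift}

The aim of this section is to prove that, up to lifts, part $(i)$ of Proposition~\ref{prop_accept_regular} has a converse.

\begin{prop}
\label{prop_sdp_lift}
Let $S$ be an $\R$-regular restriction of $\X$, and let $r\in\N$. There is an $r$-lift $\varphi:\Y\to\X$ such that $\varphi^*S$ is the support of an SDP solution for $\Y$.
\end{prop}

Let $\mu$ be an LP solution with support $S$. For a single constraint $c$, one gets SDP vectors from a word that lists the centred unit vectors $\be_a-\mu_c$ with frequencies $\mu_c(a)$. The words obtained in this way project to words with the same content at each variable, but they need not have a common prefix. A prefix made of directions would be common to all constraints and, by regularity, it can display all of the letters. However, it adds unwanted covariance. We compensate for this by sampling the rest of the word from perturbations $\mu+h$ of $\mu$, which lowers the covariance by a controlled amount.

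\begin{lem}
\label{lem_sdp_words}
Let $\Sigma$ be an $\R$-regular system. There are a positive LP solution $\mu$, integers $1\leq d\leq m$, a number $\kappa>0$, and a word $w_c$ of length $m$ over $\Q^{D_c}$ for each constraint $c$, such that
\begin{align}
\label{eqn_covariance}
\sum_{j\in[m]}w_c(j)\,w_c(j)^T=\kappa\,\big(\diag(\mu_c)-\mu_c\mu_c^T\big)
\end{align}
and the words $u_e=\pi_e\circ w_c$, for $e:c\to v$, satisfy the hypothesis of Lemma~\ref{lem_word_lift}$(ii)$.
\end{lem}
\begin{proof}
The LP solutions form a rational polytope, so we may take $\mu$ positive and rational. Let $h^1,\dots,h^n$ be a basis of the space of rational directions, scaled so that all families $\mu\pm h^i$ are positive, and set $F=\{0,\pm h^1,\dots,\pm h^n\}$.

We start with the prefix. By Lemma~\ref{lem_directions}, for each variable $v$, each $b\in D_v$, and each $h\in F$, there is a rational direction $g$ such that
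\begin{align}
\label{eqn_prefix}
g_v=\be_b-\mu_v-h_v.
\end{align}
Choose one for each triple $(v,b,h)$ and list them as $g^1,\dots,g^q$. Let $\gamma_j\in\Q^n$ be the coordinate vector of $g^j$ in the chosen basis. Take $L\in\N$ such that $L(\mu+h)$ is integral for each $h\in F$ and the rational matrix
\[
W=2L\,I_n-\sum_{j\in[q]}\gamma_j\gamma_j^T
\]
is positive definite. Completing squares writes $W$ as a combination, with positive rational coefficients, of matrices $\gamma\gamma^T$ with $\gamma\in\Q^n$. The coefficients can be removed, because $\alpha/\beta$ is the sum of $\alpha\beta$ copies of $(1/\beta)^2$ for $\alpha,\beta\in\N$. Therefore, we can extend our list to a list $g^1,\dots,g^d$ of rational directions whose coordinate vectors satisfy $\sum_{j\in[d]}\gamma_j\gamma_j^T=2L\,I_n$. (If $n=0$, we simply take $d=q$.) It follows that, for each constraint $c$,
\begin{align}
\label{eqn_prefix_covariance}
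\sum_{j\in[d]}g^j_c(g^j_c)^T=2L\sum_{i\in[n]}h^i_c(h^i_c)^T=L\sum_{h\in F}h_ch_c^T.
\end{align}

We let $w_c$ begin with $g^1_c,\dots,g^d_c$ and continue, in any order, with
\[
L(\mu_c+h_c)(a)\ \mbox{ copies of the letter }\ \be_a-\mu_c-h_c,\qquad\mbox{for each }h\in F\mbox{ and }a\in D_c.
\]
Its length is $m=d+L|F|$, independently of $c$. Any probability vector $x$ satisfies $\sum_ax(a)(\be_a-x)(\be_a-x)^T=\diag(x)-xx^T$. Using that $\sum_{h\in F}h=0$, we find
\begin{align*}
\sum_{j>d}w_c(j)w_c(j)^T
&=L\sum_{h\in F}\big(\diag(\mu_c+h_c)-(\mu_c+h_c)(\mu_c+h_c)^T\big)\\
&=L|F|\big(\diag(\mu_c)-\mu_c\mu_c^T\big)-L\sum_{h\in F}h_ch_c^T.
\end{align*}
Adding~\eqref{eqn_prefix_covariance} gives~\eqref{eqn_covariance} with $\kappa=L|F|$.

Finally, take an arc $e:c\to v$. By consistency, $u_e$ begins with $g^1_v,\dots,g^d_v$. The rest of it consists of $L(\mu_v+h_v)(b)$ copies of $\be_b-\mu_v-h_v$ for each $h\in F$ and $b\in D_v$. Hence, both the prefix and the content of $u_e$ depend only on $v$. By~\eqref{eqn_prefix}, each letter of $u_e$ occurs in the prefix.
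\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_sdp_lift}]
Apply Lemma~\ref{lem_sdp_words} to $\Sigma_S$, and let $\Y=\Y_\cP$ be the $r$-lift given by Lemma~\ref{lem_word_lift}$(ii)$, where $\cP$ is the set of balanced maps $[N]\to[m]$. Set $\theta=\sqrt{m/(\kappa N)}$. For a node $t$ of $\X$ and a word $y$ of length $N$ over $\Q^{D_t}\subseteq\R^{A_t}$, consider the matrix
\[
M(t,y)=\begin{bmatrix}\mu_t&\theta y(1)&\cdots&\theta y(N)\end{bmatrix}.
\]
We assign $M(v,y)$ to the variable $(v,y)$ of $\Y$, and $M(c,w_c\circ p)$ to the constraint $c^p$. For each arc $e:c\to v$, we have $\pi_eM(c,w_c\circ p)=M(v,u_e\circ p)$, so the equations on the arcs of $\Y$ hold. Since $p$ is balanced,~\eqref{eqn_covariance} yields
\[
M(c,w_c\circ p)\,M(c,w_c\circ p)^T=\mu_c\mu_c^T+\theta^2\,\frac{N}{m}\,\kappa\big(\diag(\mu_c)-\mu_c\mu_c^T\big)=\diag(\mu_c).
\]
Each variable $(v,y)$ of $\Y$ has an incoming arc, so $M(v,y)M(v,y)^T=\diag(\mu_v)$ by~\eqref{eqn_diag}. We have thus obtained an SDP solution, and its support is $\varphi^*S$.
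\end{proof}

\begin{rem}
Each letter above sums to $0$, so the rows of every matrix $M(t,y)$ in the solution sum to the same unit vector $(1,0,\dots,0)$. Hence, our results also hold for the formulation of $\SDP$ that requires such a common vector.
\end{rem}

\section{A lift for singleton tests}
\label{sec_singleton_lift}

In a regular system, each unit vector at a constraint extends to a consistent family, which may have negative entries. A singleton test needs a nonnegative extension. We now show that a lift provides one. In order to handle iterated singleton tests, we also make the support of the extension regular.

\begin{prop}
\label{prop_singleton_lift}
Let $S$ be a $\KK$-regular restriction of $\X$, and let $r\in\N$. There are an $r$-lift $\varphi:\Y\to\X$ and $\KK$-regular restrictions $S^1,\dots,S^N\subseteq\varphi^*S$ of $\Y$ with the following property: For each constraint $c$ of $\Y$ and each $a\in(\varphi^*S)_c$, there is $j\in[N]$ such that $S^j_c=\{a\}$.
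\end{prop}

The proof has two parts. First, we show that any local distribution can be propagated through the system by a process that terminates. Then we record this process, in reverse order, as a family of words.

\subsection{Patches}

Throughout this subsection and the next, $\Sigma$ is a $\KK$-regular system with a positive LP solution $\mu$. A \emph{state} is a pair $(t,x)$, where $t$ is a node and $x$ is a probability vector on $D_t$. The state is \emph{positive} if all entries of $x$ are positive.

\begin{defn}
\label{defn_patch}
A \emph{patch} consists of a nonempty set $P$ of nodes and a state $(s,x_s)$ for each $s\in P$, such that
\begin{enumerate}
\item[(P1)] for each arc $e:c\to v$ with $v\in P$, we have $c\in P$ and $\pi_ex_c=x_v$;
\item[(P2)] the \emph{system of the patch}, formed by the nodes in $P$, the arcs between them, and the sets $\supp x_s$, is $\KK$-regular.
\end{enumerate}
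An arc $e:c\to v$ \emph{leaves} the patch if $c\in P$ and $v\notin P$. In this case, $(v,\pi_ex_c)$ is a \emph{boundary state} of the patch. The patch is \emph{positive} if all of its states are positive.
\end{defn}

Different leaving arcs may give different boundary states at the same variable. The boundary states of a positive patch are positive, since the maps $\pi_e$ are surjective. The next lemma extends a state for as long as this can be done without averaging its density with respect to $\mu$.

\begin{lem}
\label{lem_patch_exists}
Each state $(t,x)$ belongs to a patch $(s,x_s)_{s\in P}$ whose densities $\rho_s=x_s/\mu_s:D_s\to\R$ satisfy the following:
\begin{enumerate}
\item[$(i)$] the distribution of $\rho_s(a)$, for $a$ drawn from $\mu_s$, is the same for all $s\in P$;
\item[$(ii)$] for each leaving arc $e:c\to v$, the function $\rho_c$ is nonconstant on some fibre of $\pi_e$.
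\end{enumerate}
\end{lem}
\begin{proof}
Let $Q$ be the set of nodes $s$ for which there is a function $\rho_s:D_s\to\R$ such that
\[
\langle\rho_s,\lambda_s\rangle=\langle x/\mu_t,\lambda_t\rangle\qquad\mbox{for all }\lambda\in\Lambda_\KK(\Sigma).
\]
By (R2), such a function is unique. In particular, $t\in Q$ and $\rho_t=x/\mu_t$. For an arc $e:c\to v$ and any $\rho:D_v\to\R$, we have $\langle\rho\circ\pi_e,\lambda_c\rangle=\langle\rho,\lambda_v\rangle$. Hence, $v\in Q$ if and only if $c\in Q$ and $\rho_c$ is constant on the fibres of $\pi_e$, in which case $\rho_c=\rho_v\circ\pi_e$.

Let $P$ be the connected component of $t$ in the undirected graph induced on $Q$, and let $x_s$ be the entrywise product of $\rho_s$ and $\mu_s$. The equivalence above gives $(ii)$. Along each arc within $P$, we have $\rho_c=\rho_v\circ\pi_e$ and $\pi_e\mu_c=\mu_v$. This gives $(i)$, and it follows that each $x_s$ is a probability vector and that (P1) holds.

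We are left to check (P2). The vectors $x_s$ witness (R1). Take $\lambda\in\Lambda_\KK(\Sigma)$ and, for each $s\in P$, delete the entries of $\lambda_s$ outside $\supp x_s$. The resulting family is consistent on $P$, because $\supp x_c=\pi_e^{-1}(\supp x_v)$ for each arc within $P$. Therefore, (R2) for the system of the patch follows from (R2) for $\Sigma$.
\end{proof}

A set $\cD$ of states is \emph{closed} if it contains all states of each patch whose boundary states lie in $\cD$. It is \emph{weakly closed} if this holds for positive patches.

\begin{lem}
\label{lem_weakly_closed}
A weakly closed set contains all positive states.
\end{lem}
\begin{proof}
A \emph{derivation} is a finite sequence of positive patches in which each boundary state of each patch is a state of an earlier patch. Let $\cD_0$ be the set of all states of patches in derivations. It is contained in every weakly closed set. It is itself weakly closed, since derivations can be concatenated. We show that it contains all positive states.

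View the positive states as a disjoint union of finitely many open simplices. We claim that $\cD_0$ is open in this space. Take a derivation containing $(t,x)$ and a sufficiently small direction $h$, and replace each state $(s,x_s)$ in it by $(s,x_s+h_s)$. This preserves (P1), and it does not change the systems of the patches. Boundary states are shifted in the same way, so we get a derivation containing $(t,x+h_t)$. By Lemma~\ref{lem_directions}, the linear map $h\mapsto h_t$ is onto the vectors that sum to $0$. Hence, the vectors $x+h_t$ cover a neighbourhood of $x$ in its simplex, as claimed.

Consider the continuous function
\[
\Phi(t,x)=-\sum_{a\in D_t}\mu_t(a)\log\frac{x(a)}{\mu_t(a)}
\]
on positive states. An upper bound on $\Phi$ keeps all entries of $x$ away from $0$, so the sublevel sets of $\Phi$ are compact. Suppose that some positive state is not in $\cD_0$. Since $\cD_0$ is open, there is such a state $(t,x)$ that minimises $\Phi$. Take the patch given by Lemma~\ref{lem_patch_exists}. By part $(i)$ of that lemma, the patch is positive and $\Phi$ takes the value $\Phi(t,x)$ on all of its states. For a leaving arc $e:c\to v$, the density $(\pi_ex_c)/\mu_v$ is obtained by averaging $\rho_c$ over the fibres of $\pi_e$ with weights proportional to $\mu_c$. Part $(ii)$ and the strict convexity of $-\log$ give
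\[
\Phi(v,\pi_ex_c)<\Phi(c,x_c)=\Phi(t,x).
\]
By minimality, all boundary states are in $\cD_0$. Hence, $(t,x)\in\cD_0$, a contradiction.
\end{proof}

\begin{lem}
\label{lem_closed}
A closed set contains all states.
\end{lem}
\begin{proof}
Suppose that a closed set $\cD$ misses some state. The quantity $\mu_t(\supp x)$ takes finitely many values, so we can choose $(t,x)\notin\cD$ for which it is maximum. Denote this maximum by $\alpha$. Apply Lemma~\ref{lem_patch_exists} to the state at $t$ given by $\mu_t$ conditioned on $\supp x$. Let $\Sigma'$ be the system of the resulting patch, with node set $P$ and sets $E_s\subseteq D_s$. By part $(i)$ of that lemma, each $\rho_s$ is $1/\alpha$ times the indicator function of $E_s$, and $\mu_s(E_s)=\alpha$.

Let $e:c\to v$ be an arc leaving $P$. By part $(ii)$, the set $\pi_e^{-1}(\pi_e(E_c))$ properly contains $E_c$, so $\mu_v(\pi_e(E_c))>\alpha$. By the choice of $\alpha$,
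\begin{align}
\label{eqn_larger_support}
\mbox{each state at }v\mbox{ with support }\pi_e(E_c)\mbox{ belongs to }\cD.
\end{align}
Every arc of $\Sigma$ into a variable of $P$ is an arc of $\Sigma'$. Hence, a positive patch of $\Sigma'$ is also a patch of $\Sigma$. Each of its boundary states in $\Sigma$ is either a boundary state in $\Sigma'$ or one of the states in~\eqref{eqn_larger_support}. It follows that the states of $\Sigma'$ belonging to $\cD$ form a weakly closed set for $\Sigma'$. Now, $\Sigma'$ is $\KK$-regular by (P2), and $(t,x)$ is a positive state of $\Sigma'$ since $E_t=\supp x$. Lemma~\ref{lem_weakly_closed}, applied to $\Sigma'$, yields $(t,x)\in\cD$, a contradiction.
\end{proof}

\subsection{Scripts}

Let $n=\sum_t|D_t|$. A \emph{letter at $t$} is a pair $(x,G)$, where $(t,x)$ is a state and $G:\KK^n\to\KK^{D_t}$ is a $\KK$-linear map whose image is $\KK^{\supp x}$. The role of $G$ is to carry a witness of (R2) into the lift. Each state extends to a letter, as $n\geq|D_t|$. An arc $e:c\to v$ sends a letter $(x,G)$ at $c$ to the letter $\pi_e(x,G)=(\pi_ex,\pi_eG)$ at $v$.

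\begin{lem}
\label{lem_decorate}
Let $(s,x_s)_{s\in P}$ be a patch, let $t\in P$, and let $(x_t,G)$ be a letter at $t$. There are letters $(x_s,G_s)$ for $s\in P$ such that $G_t=G$ and $\pi_eG_c=G_v$ for each arc $e:c\to v$ within $P$.
\end{lem}
\begin{proof}
Let $\Lambda$ be the module of consistent families over $\KK$ in the system of the patch, and let $q_s:\Lambda\to\KK^{\supp x_s}$ be the projections, which are surjective by (P2). Set $E=\supp x_t$. Both $q_t$ and $G$ are surjections onto the free module $\KK^E$, so they split:
\[
\Lambda\cong\KK^E\oplus\ker q_t,\qquad\KK^n\cong\KK^E\oplus\ker G.
\]
Since $\Lambda$ embeds in $\KK^n$ and $\KK\in\{\R,\Z\}$, both kernels are free, and the rank of $\ker q_t$ is at most $n-|E|$, which is the rank of $\ker G$. Mapping $\ker G$ onto $\ker q_t$, we obtain a linear surjection $\tilde G:\KK^n\to\Lambda$ with $q_t\tilde G=G$. We set $G_s=q_s\tilde G$.
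\end{proof}

A \emph{script} is a family of words $w_c$ of a common positive length, one for each constraint $c$, such that $w_c$ consists of letters at $c$ and, for each variable $v$, the list $\first(\pi_e\circ w_c)$ is the same for all arcs $e:c\to v$. We say that a letter \emph{occurs} at $c$ if it is in $w_c$, and that it occurs at $v$ if it is in this common list. The list of first occurrences in a concatenation is determined by the lists of the factors. Hence, a concatenation of scripts is a script.

\begin{lem}
\label{lem_scripts}
Each letter at each node occurs there in some script.
\end{lem}
\begin{proof}
The states $(t,\mu_t)$, for all nodes $t$, form a patch. Applying Lemma~\ref{lem_decorate} to it, we get a script $w^0$ of length $1$.

Let $\cD$ be the set of states $(t,x)$ such that every letter of the form $(x,G)$ occurs at $t$ in some script. By Lemma~\ref{lem_closed}, it suffices to show that $\cD$ is closed. Take a patch $(s,x_s)_{s\in P}$ whose boundary states are in $\cD$, a node $t\in P$, and a letter $(x_t,G)$. Let $(x_s,G_s)$ be the letters given by Lemma~\ref{lem_decorate}. For each leaving arc $e:c\to v$, some script contains $\pi_e(x_c,G_c)$ at $v$. Let $w$ be the concatenation of $w^0$ and these scripts. Append to $w_c$ the letter $(x_c,G_c)$ if $c\in P$, and the only letter of $w^0_c$ otherwise.

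If $v\in P$, all arcs into $v$ come from $P$ by (P1), and they all send the appended letter to $(x_v,G_v)$. If $v\notin P$, each arc into $v$ sends the appended letter to one that already occurs at $v$ in $w$, so the lists at $v$ do not change. The extended family is therefore a script, and $(x_t,G)$ occurs at $t$ in it.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_singleton_lift}]
Take $\Sigma=\Sigma_S$. By Lemma~\ref{lem_scripts} and concatenation, there is a script $(w_c)$, of some length $m$, such that $w_c$ contains a letter of the form $(\be_a,G)$ for each constraint $c$ and each $a\in S_c$. The words $u_e=\pi_e\circ w_c$ use finitely many letters and satisfy the hypothesis of Lemma~\ref{lem_word_lift}$(i)$. Let $\Y=\Y_\cP$ be the resulting $r$-lift, where $\cP$ is the set of surjections $[N]\to[m]$.

Fix $j\in[N]$. Assign the letter $y(j)$ to the variable $(v,y)$ of $\Y$, and the letter $w_c(p(j))$ to the constraint $c^p$. Write $(x_s,G_s)$ for the letter assigned to a node $s$ of $\Y$. By construction, each arc of $\Y$ sends the letter of its constraint to the letter of its variable. Thus, $(x_s)_s$ is an LP solution for $\Y$, and we let $S^j\subseteq\varphi^*S$ be its support. For each $z\in\KK^n$, the family $(G_sz)_s$ belongs to $\Lambda_\KK(\Sigma_{S^j})$. Since the image of $G_s$ is $\KK^{\supp x_s}$, it follows that $S^j$ is $\KK$-regular.

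Finally, take a constraint $c^p$ and $a\in S_c$. As $p$ is surjective, $w_c(p(j))$ has the form $(\be_a,G)$ for some $j$. For this $j$, we have $S^j_{c^p}=\{a\}$.
\end{proof}

\section{A proof of Theorem~\ref{thm_main}}
\label{sec_proof}

We now combine the two lifts. We say that a test $T$ is \emph{$\KK$-liftable} if, for each instance $\X$, each $\KK$-regular restriction $S$ of $\X$, and each $r\in\N$, there is an $r$-lift $\varphi:\Y\to\X$ such that $T$ accepts $(\Y,\varphi^*S)$.

\begin{prop}
\label{prop_liftable}
The tests $\BLP$ and $\SDP$ are $\R$-liftable, and the tests $\BA$ and $\SDA$ are $\Z$-liftable. If a monotone test $T$ is $\KK$-liftable, so is $\Singl(T)$.
\end{prop}
\begin{proof}
Let $S$ be a $\KK$-regular restriction of $\X$. By Proposition~\ref{prop_sdp_lift}, there is an $r$-lift $\varphi:\Y\to\X$ such that $\varphi^*S$ is the support of an SDP solution and, hence, of an LP solution. If $\KK=\Z$, then $\AIP$ accepts $(\Y,\varphi^*S)$ by Proposition~\ref{prop_accept_regular}$(iv)$ and~\eqref{eqn_monotone}. This proves the first claim.

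For the second claim, let $\Y_0\to\X$ and $S^1,\dots,S^N$ be given by Proposition~\ref{prop_singleton_lift}. We build a chain of $r$-lifts
\[
\Y_N\to\Y_{N-1}\to\dots\to\Y_0\to\X.
\]
Given $\Y_{j-1}$, the pullback of $S^j$ to $\Y_{j-1}$ is $\KK$-regular. Hence, we can choose $\Y_j$ so that $T$ accepts the pullback of $S^j$ to $\Y_j$. Let $\psi:\Y_N\to\Y_0$ and $\varphi:\Y_N\to\X$ be the compositions. Then $\varphi$ is an $r$-lift and, by~\eqref{eqn_monotone}, $T$ accepts $(\Y_N,\psi^*S^j)$ for every $j$.

Take a constraint $c$ of $\Y_N$ and $a\in(\varphi^*S)_c$. For some $j$, we have $S^j_{\psi(c)}=\{a\}$ and, thus, $\psi^*S^j\subseteq(\varphi^*S)[c\mapsto a]$. Using~\eqref{eqn_monotone} again, we conclude that $\varphi^*S$ is $T$-stable.
\end{proof}

\begin{thm*}[Theorem~\ref{thm_main} restated]
Let $(\A,\B)$ be a finite $\PCSP$ template. In each of the following three groups, either every test solves $\PCSP(\A,\B)$ or none does:
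\begin{enumerate}
\item[$(a)$] $\SDP$, and the tests $\Singl^k(\BLP)$ and $\Singl^k(\SDP)$ for all $k\geq 1$;
\item[$(b)$] $\SDA$ and $\CLAP$;
\item[$(c)$] the tests $\Singl^k(\BA)$ and $\Singl^k(\SDA)$ for all $k\geq 1$.
\end{enumerate}
\end{thm*}
\begin{proof}
We associate a class of instances with each group:
\begin{itemize}
\item $\mathcal{C}_a$ consists of the instances having an $\R$-regular restriction;
\item $\mathcal{C}_b$ consists of the instances having an $\R$-regular restriction accepted by $\AIP$;
\item $\mathcal{C}_c$ consists of the instances having a $\Z$-regular restriction.
\end{itemize}
Let $T$ be a test in one of the groups, and let $\mathcal{C}$ be the corresponding class. We show that $T$ solves $\PCSP(\A,\B)$ if and only if every instance in $\mathcal{C}$ is homomorphic to $\B$. The theorem follows, as the latter condition depends only on the group.

For the ``if'' part, it suffices to check that every instance accepted by $T$ is in $\mathcal{C}$. Recall that removing an application of $\Singl$ preserves acceptance. In group $(a)$, the instance is therefore accepted by $\SDP$ or by $\Singl(\BLP)$, and we use parts $(i)$ and $(ii)$ of Proposition~\ref{prop_accept_regular}. The same two parts deal with group $(b)$. In group $(c)$, the instance has a $\BA$-stable or an $\SDA$-stable restriction. Since $\BA$ accepts whenever $\SDA$ does, this restriction is $\BA$-stable in either case, and we use part $(iii)$.

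For the ``only if'' part, let $\X\in\mathcal{C}$, as witnessed by a restriction $S$, and set $r=|B|$. We claim that $T$ accepts some $r$-lift $\Y$ of $\X$. For groups $(a)$ and $(c)$, this follows from Proposition~\ref{prop_liftable} by induction on $k$. For $\SDA$, Proposition~\ref{prop_sdp_lift} gives an $r$-lift $\varphi:\Y\to\X$ such that $\varphi^*S$ is the support of an SDP solution. For $\CLAP$, Proposition~\ref{prop_singleton_lift} gives one such that $\varphi^*S$ is $\BLP$-stable. In both cases, $\AIP$ accepts $(\Y,\varphi^*S)$ by~\eqref{eqn_monotone}, so the claim holds. If $T$ solves $\PCSP(\A,\B)$, we obtain $\Y\to\B$. By the definition of an $r$-lift, it follows that $\X\to\B$.
\end{proof}

\appendix

\section{Notes on the relaxations}
\label{app_notes}

\subsection{SDP and singleton BLP on individual instances}
\label{app_incomparable}

The next two examples show that neither of the two lifts can be avoided.

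\begin{example}
\label{example_clique}
Let $\A$ be the $4$-clique and let $\X$ be the $5$-clique. If we fix the colours of the ends of one edge, we obtain an LP solution by giving the other three vertices the uniform distribution on the two unused colours. Hence, $\Singl(\BLP)$ accepts $\X$.

Suppose that there is an SDP solution, and let $z_{v,a}$ be the row of $M_v$ indexed by $a$. Since $\X$ is connected, the unit vector $z=\sum_az_{v,a}$ does not depend on $v$, and $\langle z,z_{v,a}\rangle=\|z_{v,a}\|^2$. For a fixed colour $a$, the five vectors $z_{v,a}$ are pairwise orthogonal, so $\sum_v\|z_{v,a}\|^2\leq 1$ by Bessel's inequality. Summing over $a$ gives $5\leq 4$. Hence, $\SDP$ rejects $\X$.
\end{example}

\begin{example}
\label{example_roots}
Let $\A$ have domain $\{-1,1\}$ and a single relation $R^\A$, consisting of the $4$-tuples that sum to $0$. The variables of $\X$ are the ordered pairs $ij$ of distinct elements of $[4]$. Its constraints are the tuples $(ij,jk,kl,li)$ and $(ij,ij,ji,ji)$, for all orderings $i,j,k,l$ of $[4]$.

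Set $z_{ij}=(\be_i-\be_j)/\sqrt2$, let $z$ be a unit vector orthogonal to all of these, and give the variable $ij$ the two rows $(z\pm z_{ij})/2$. For a constraint of the first type, consider the distribution on $R^\A$ that gives weight $1/4$ to each of $\pm(1,-1,1,-1)$ and weight $1/8$ to each other tuple. For the second type, consider the uniform distribution on $\pm(1,1,-1,-1)$. In both cases, the random variables $1,a_1,\dots,a_4$ have the same Gram matrix as $z$ and the four vectors of the constraint. Extend this correspondence to an isometric embedding of the space of all random variables, enlarging the ambient space if needed. The images of the indicator functions of the tuples complete an SDP solution. Hence, $\SDP$ accepts $\X$.

Given an LP solution, let $f(ij)\in[-1,1]$ be the mean of the distribution at $ij$. Then $f(ij)=-f(ji)$, and $f$ sums to $0$ along each $4$-cycle. Adding the equations for the cycles $ijkl$, $jkil$, and $kijl$ gives $f(ik)=f(ij)+f(jk)$. Thus, a constraint of the first type cannot be fixed to a tuple with two cyclically consecutive equal entries, and a $\BLP$-stable restriction can only contain the tuples $\pm(1,-1,1,-1)$ at such constraints. Within such a restriction, $f$ vanishes identically, so no constraint can be fixed at all. Hence, $\Singl(\BLP)$ rejects $\X$.
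\end{example}

It follows that Theorem~\ref{thm_main} needs $\B$ to be finite. Let $T$ be the test that rejects in either example, and let $\B$ be the disjoint union of all finite instances accepted by $T$, up to isomorphism. Then $\A\to\B$, and $T$ solves $\PCSP(\A,\B)$. The instance $\X$ is connected and rejected by $T$, so $\X\not\to\B$ by~\eqref{eqn_monotone}. Therefore, the other test does not solve $\PCSP(\A,\B)$.

\subsection{Sherali--Adams}

A solution to the $k$-th level of the Sherali--Adams hierarchy assigns to each set $U$ of at most $k$ variables a probability distribution on the partial homomorphisms from $\X$ to $\A$ with domain $U$, in such a way that the distributions agree under taking marginals.

\begin{cor}
\label{cor_SA}
Let $(\A,\B)$ be a finite template whose relations have arity at most $q$. If $\SDP$ solves $\PCSP(\A,\B)$, so does level $2q$ of the Sherali--Adams hierarchy.
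\end{cor}
\begin{proof}
Take a solution to level $2q$ for $\X$, and let $S_c$ be the support of the distribution that it induces on a constraint $c$. Fix $c$ and $a\in S_c$. For each node $t$, the variables of $c$ and $t$ have a joint distribution. Condition it on the event that $c$ takes the value $a$, and take the marginal at $t$. This gives an LP solution supported within $S[c\mapsto a]$. Hence, $S$ is $\BLP$-stable, and $\X\to\B$ by Theorem~\ref{thm_main}$(a)$.
\end{proof}

We do not know whether some level of the Sherali--Adams or Sum-of-Squares hierarchy solves a finite $\PCSP$ that $\SDP$ does not.

{\small
\begin{thebibliography}{99}

\bibitem{AGH17}
P.~Austrin, V.~Guruswami, and J.~H{\aa}stad.
$(2+\varepsilon)$-Sat is NP-hard.
\emph{SIAM J. Comput.}, 46(5), 2017.

\bibitem{BBKO21}
L.~Barto, J.~Bul\'in, A.~Krokhin, and J.~Opr\v{s}al.
Algebraic approach to promise constraint satisfaction.
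\emph{J. ACM}, 68(4), 2021.

\bibitem{BK16}
L.~Barto and M.~Kozik.
Robustly solvable constraint satisfaction problems.
\emph{SIAM J. Comput.}, 45(4), 2016.

\bibitem{BG21}
J.~Brakensiek and V.~Guruswami.
Promise constraint satisfaction: Algebraic structure and a symmetric Boolean dichotomy.
\emph{SIAM J. Comput.}, 50(6), 2021.

\bibitem{BGS23}
J.~Brakensiek, V.~Guruswami, and S.~Sandeep.
SDPs and robust satisfiability of promise CSP.
In \emph{Proc. STOC}, 2023. arXiv:2211.08373.

\bibitem{BGWZ20}
J.~Brakensiek, V.~Guruswami, M.~Wrochna, and S.~\v{Z}ivn\'y.
The power of the combined basic linear programming and affine relaxation for promise constraint satisfaction problems.
\emph{SIAM J. Comput.}, 49(6), 2020.

\bibitem{CZclap}
L.~Ciardo and S.~\v{Z}ivn\'y.
CLAP: A new algorithm for promise CSPs.
\emph{SIAM J. Comput.}, 52(1), 2023. arXiv:2107.05018.

\bibitem{CZminions}
L.~Ciardo and S.~\v{Z}ivn\'y.
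Hierarchies of minion tests for PCSPs through tensors.
In \emph{Proc. SODA}, 2023.

\bibitem{CZsda}
L.~Ciardo and S.~\v{Z}ivn\'y.
Semidefinite programming and linear equations vs.\ homomorphism problems.
In \emph{Proc. STOC}, 2024. arXiv:2311.00882.

\bibitem{FV98}
T.~Feder and M.~Y. Vardi.
The computational structure of monotone monadic SNP and constraint satisfaction: A study through Datalog and group theory.
\emph{SIAM J. Comput.}, 28(1), 1998.

\bibitem{FR90}
P.~Frankl and V.~R\"odl.
A partition property of simplices in Euclidean space.
\emph{J. Amer. Math. Soc.}, 3(1), 1990.

\bibitem{GR71}
R.~L. Graham and B.~L. Rothschild.
Ramsey's theorem for $n$-parameter sets.
\emph{Trans. Amer. Math. Soc.}, 159, 1971.

\bibitem{HKST26}
J.~Hubi\v{c}ka, M.~Kone\v{c}n\'y, M.~Soki\'c, and S.~Todor\v{c}evi\'c.
The homogeneous dual Ramsey theorem via Hales--Jewett with prescribed variable density.
arXiv:2612.30251, 2026.

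\bibitem{KST17}
A.~S. Kechris, M.~Soki\'c, and S.~Todor\v{c}evi\'c.
Ramsey properties of finite measure algebras and topological dynamics of the group of measure preserving automorphisms: Some remarks and an open problem.
In \emph{Foundations of Mathematics}, Contemp. Math. 690, AMS, 2017.

\bibitem{Kozik21}
M.~Kozik.
Solving CSPs using weak local consistency.
\emph{SIAM J. Comput.}, 50(4), 2021.

\bibitem{NR89}
J.~Ne\v{s}et\v{r}il and V.~R\"odl.
The partite construction and Ramsey set systems.
\emph{Discrete Math.}, 75, 1989.

\bibitem{Rag08}
P.~Raghavendra.
Optimal algorithms and inapproximability results for every CSP?
In \emph{Proc. STOC}, 2008.

\bibitem{TZ18}
J.~Thapper and S.~\v{Z}ivn\'y.
The limits of SDP relaxations for general-valued CSPs.
\emph{ACM Trans. Comput. Theory}, 10(3), 2018.

\bibitem{Zhuk25}
D.~Zhuk.
Singleton algorithms for the Constraint Satisfaction Problem.
arXiv:2509.18434, 2025.

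\end{thebibliography}
}

\end{document}
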